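\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{geometry}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\haus}{\mathcal{H}}
\newcommand{\folding}{\mathfrak{f}}
\newcommand{\sclass}{\mathscr{S}}
\newcommand{\mclass}{\mathscr{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\ind}{index}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title[The Optimal Index Bound for the Singular Set]{The Optimal Index Bound for the Singular Set of Minimal Hypersurfaces}
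\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a codimension one stationary integral $n$-varifold, $n\geq 8$, with bounded mass, $\haus^{n-1}$-null singular set, and regular part of index $I$. We prove that the upper $(n-7)$-dimensional Minkowski content of its singular set is locally at most $C(1+I)^{6/(n-1)}$, and we construct examples in flat tori which show that this exponent is optimal in every dimension. The exponents previously known were $1$ for the Minkowski content, due to Aiex, McCurdy and Minter, and $7/n$ for the Hausdorff measure, due to Song. The upper bound comes from an estimate on the oscillation of the tangent plane which holds for all codimension one stationary varifolds.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine how fast the singular set of a minimal hypersurface of bounded area can grow with the Morse index. We work with codimension one stationary integral varifolds whose regular part has finite index (the terminology is recalled in Section \ref{sec:prelim}). For $I\geq 0$ and $r>0$, put
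$$\Psi_I(r):=(1+I)^{\frac{6}{n-1}}+\min\{Ir^{n-7},r^{-7}\}.$$
When $n\geq 8$, this function satisfies
\begin{equation}\label{E:psi}
\Psi_I(r)\leq 2(1+I)^{\frac{6}{n-1}}\ \text{ if } r\leq (1+I)^{-\frac1{n-1}},\qquad \Psi_I(r)\leq 2(1+I)^{\frac 7n}\ \text{ for all }r.
\end{equation}
In Euclidean space we prove the following.

\begin{thmx}\label{thm:A}
Given $n\geq 8$ and $\Lambda>0$, there is $C_0=C_0(n,\Lambda)$ with the following property. Let $V$ be a stationary integral $n$-varifold in $B_2\subset\R^{n+1}$ with \textnormal{(i)} $\|V\|(B_2)\leq\Lambda$, \textnormal{(ii)} $I:=\ind(\reg V)<\infty$, and \textnormal{(iii)} $\haus^{n-1}(\sing V)=0$. Then for every $r\in(0,1/2]$,
$$\haus^{n+1}\big(B_{r/8}(\sing V)\cap B_{1/2}\big)\leq C_0\Psi_I(r)\,r^8,\qquad \|V\|\big(B_{r/8}(\sing V)\cap B_{1/2}\big)\leq C_0\Psi_I(r)\,r^7.$$
Moreover, the Hausdorff measure and upper Minkowski content of the singular set satisfy
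$$\haus^{n-7}(\sing V\cap B_{1/2})+\mathcal{M}^{*n-7}(\sing V\cap B_{1/2})\leq C_0(1+I)^{\frac{6}{n-1}}.$$
\end{thmx}

The same estimates hold in a Riemannian manifold of bounded geometry.

\begin{thmx}\label{thm:B}
Let $n\geq 8$ and $\Lambda,K>0$. Let $(N^{n+1},g)$ be a smooth Riemannian manifold with a point $0\in N$ such that $|\textnormal{sec}|\leq K$ and $\textnormal{inj}\geq K^{-1}$ on $B^N_2(0)$. If $V$ is a stationary integral $n$-varifold in $B^N_2(0)$ satisfying \textnormal{(i)--(iii)}, then the conclusions of Theorem \ref{thm:A} hold, with geodesic balls and neighbourhoods in place of Euclidean ones and with $C_0=C_0(n,\Lambda,K)$.
\end{thmx}

Covering a closed manifold by finitely many balls gives a global statement.

\begin{thmx}\label{thm:C}
Let $n\geq 8$, and let $V$ be a stationary integral $n$-varifold in a closed Riemannian manifold $(N^{n+1},g)$ with $\|V\|(N)\leq\Lambda$, $I:=\ind(\reg V)<\infty$ and $\haus^{n-1}(\sing V)=0$. Then, with $C_0=C_0(\Lambda,N,g)$ and for every $r\in(0,1/2]$,
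$$\haus^{n+1}\big(B^N_{r/8}(\sing V)\big)\leq C_0\Psi_I(r)\,r^8,\qquad \|V\|\big(B^N_{r/8}(\sing V)\big)\leq C_0\Psi_I(r)\,r^7,$$
$$\haus^{n-7}(\sing V)+\mathcal{M}^{*n-7}(\sing V)\leq C_0(1+I)^{\frac6{n-1}}.$$
\end{thmx}

Our last theorem shows that the exponent is optimal. It includes the case $n=7$.

\begin{thmx}\label{thm:D}
Let $n\geq 7$ and $\T^{n+1}:=\R^{n+1}/(2\Z)^{n+1}$. There is $C=C(n)$ such that for every sufficiently large integer $k$ there is a stationary integral $n$-varifold $\Sigma_k$ in $\T^{n+1}$, of multiplicity one and mass at most $2^{n+1}\sqrt2$, whose singular set is a finite union of flat $(n-7)$-tori and which satisfies
$$\ind(\reg\Sigma_k)\leq Ck^{n-1},\qquad \haus^{n-7}(\sing\Sigma_k)\geq k^6,$$
$$\haus^{n+1}\big(B_r(\sing\Sigma_k)\big)\geq C^{-1}k^6r^8\quad\text{for }0<r\leq 1/k.$$
The exponent $6/(n-1)$ cannot be lowered in any of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}.
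\end{thmx}

For area minimising hypersurfaces, tubular neighbourhood estimates of this kind are due to A.~Naber and D.~Valtorta \cite{NV}. The first bound in terms of the index is that of A.~Song \cite{Song}, who proved in closed manifolds that, for $n\geq 7$,
\begin{equation}\label{E:song}
\haus^{n-7}(\sing V)\leq C(\Lambda,N,g)(1+I)^{7/n}.
\end{equation}
N.~S.~Aiex, S.~McCurdy and P.~Minter \cite{AMM} then proved the estimates of Theorems \ref{thm:A}--\ref{thm:C} with $1+I$ in place of both $\Psi_I(r)$ and $(1+I)^{6/(n-1)}$. They recently extended these linear bounds to hypersurfaces of prescribed mean curvature \cite{AMM2}. Since $\frac6{n-1}<\frac7n<1$ for $n\geq 8$, our results improve on \eqref{E:song} and, by \eqref{E:psi}, lower the exponent in \cite{AMM} at every radius. Song expected \eqref{E:song} to be sharp up to the constant \cite[Introduction]{Song}. Theorem \ref{thm:D} confirms this for $n=7$, and Theorem \ref{thm:C} disproves it for all $n\geq 8$.

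Following \cite{Song,AMM}, we sort singular points according to the radius $\rho$ of the largest stable ball about them. One such ball contributes at most $C\rho^{n-7}$ to the content. The index bounds the number of these balls by $CI$, and the mass bounds it by $C\rho^{-n}$, which leads to the exponent $7/n$. We show that there are in fact at most $C\rho^{1-n}$ of them. Each such ball is far from flat, and Theorem \ref{thm:osc} limits the number of non-flat balls of a given radius in any codimension one stationary varifold. The quantitative stratification of \cite{NV} does not give this count, as it concerns points at which the varifold is non-flat at every larger scale. Our proof uses that the stress tensor of a stationary varifold is divergence free and satisfies a positivity condition. This is in the spirit of D.~Serre's compensated integrability \cite{Serre}, although the inequality and its proof are different.

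The hypersurfaces in Theorem \ref{thm:D} resemble Scherk's desingularisation of two crossing planes, with a six-dimensional lattice of Simons cone singularities placed along the crossing. Smooth higher dimensional Scherk hypersurfaces were constructed by F.~Pacard \cite{Pacard}, and minimal hypersurfaces with boundary and many isolated singularities by N.~Smale \cite{Smale}. V.~Tkachev \cite{Tkachev} has described a periodic minimal hypersurface in $\R^4$ with conical singularities, whose index is infinite.

Two questions remain open. We do not determine the dependence of $C_0$ on $\Lambda$, a question raised in \cite{AMM}. Also, the tubular neighbourhood estimate is shown to be sharp only for $r\leq(1+I)^{-1/(n-1)}$; we do not know whether the second term of $\Psi_I$ is needed at larger radii.

\section{Preliminaries}\label{sec:prelim}

We write $B_r(x)$ for an open ball, $B_r:=B_r(0)$, and $B_r(X)$ for the open $r$-neighbourhood of a set $X$. A set is \emph{$t$-separated} if any two of its points are at distance at least $t$. For $X\subset\R^{n+1}$ we put $\mathcal{M}^{*n-7}(X):=\limsup_{r\downarrow0}\haus^{n+1}(B_r(X))/(\omega_8r^8)$.

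Our reference for varifolds is \cite{Simon}. Let $V$ be an integral $n$-varifold in an open set $U\subset\R^{n+1}$. Its unit normal $\nu$ is defined $\|V\|$-almost everywhere up to sign. The set $\reg V$ consists of the points near which $\spt\|V\|$ is a smooth embedded hypersurface, $A$ is its second fundamental form, and $\sing V:=(\spt\|V\|\cap U)\setminus\reg V$. If $V$ is stationary in $B_2$ with $\|V\|(B_2)\leq\Lambda$, the monotonicity formula gives
\begin{equation}\label{E:mono}
\begin{aligned}
\|V\|(B_\rho(x))&\leq C(n)\Lambda\rho^n &&\text{if }x\in B_{7/4},\\
\|V\|(B_\rho(x))&\geq\omega_n\rho^n &&\text{if }x\in\spt\|V\|\text{ and }B_\rho(x)\subset B_2.
\end{aligned}
\end{equation}
By the lower bound, the supports of convergent stationary integral varifolds converge locally in Hausdorff distance.

The \emph{index} of $\reg V$ in an open set $\Omega\subset U$ is the supremum of the dimensions of the subspaces of $C^1_c(\Omega\setminus\sing V;\R^{n+1})$ on which the second variation of $V$ is negative definite. If $\reg V$ is two-sided, this is the index of the form $\int(|\nabla f|^2-|A|^2f^2)\,d\|V\|$ on $C_c^1(\reg V\cap\Omega)$. We call $V$ \emph{stable} in $\Omega$ if this index is zero. Let $\sclass$ denote the class of stationary integral $n$-varifolds in $B_2$ with $\ind(\reg V)<\infty$ and $\haus^{n-1}(\sing V)=0$.

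\begin{definition}[\cite{Song,AMM}]
The stability radius of $V\in\sclass$ at $x$ is
$$s_V(x):=\sup\{\rho\geq0: V\text{ is stable in }B_\rho(x)\cap B_2\}.$$
The folding number $\folding(V)$ is the maximal number of pairwise disjoint open sets in each of which $V$ is unstable.
\end{definition}

Variations with disjoint supports are orthogonal for the second variation, so $\folding(V)\leq\ind(\reg V)$. We use two results about stable varifolds. The first combines the compactness and sheeting theorems of Schoen--Simon and Wickramasekera.

\begin{theorem}[{\cite{SS}, \cite[Theorems 3.1 and 3.3]{Wic}}]\label{thm:compact}
Let $V_j$ be stable stationary integral $n$-varifolds in $U\subset\R^{n+1}$, with $\haus^{n-1}(\sing V_j)=0$ and locally uniformly bounded mass. Then a subsequence converges to a stable stationary integral varifold $V$ whose singular set has dimension at most $n-7$, and is discrete if $n=7$. Near each point of $\reg V$, for large $j$, the varifold $V_j$ is regular and is a sum of graphs which converge smoothly to $\reg V$.
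\end{theorem}

The second is the index zero case of \cite[Theorem A]{AMM}, which rests on \cite{NV}.

\begin{theorem}\label{thm:stable}
Let $n\geq 8$. If $V\in\sclass$ is stable and $\|V\|(B_2)\leq\Lambda$, then
$$\haus^{n+1}\big(B_{r/8}(\sing V)\cap B_{1/2}\big)\leq C(n,\Lambda)r^8\qquad\text{for all }r\in(0,1/2].$$
\end{theorem}

\begin{corollary}\label{cor:stable}
Let $n\geq8$ and let $V\in\sclass$ satisfy $\|V\|(B_2)\leq\Lambda$. Suppose $y\in B_1$, $\rho\leq\min\{s_V(y),1/4\}$ and $0<r\leq\rho/16$. Then an $r$-separated subset of $\sing V\cap B_{\rho/8}(y)$ has at most $C(n,\Lambda)(\rho/r)^{n-7}$ elements.
\end{corollary}

\begin{proof}
The balls of radius $r/2$ about its points are disjoint and lie in $B_{r/2}(\sing V)\cap B_{\rho/4}(y)$. Rescale $B_\rho(y)$ to $B_2$. By \eqref{E:mono} and Theorem \ref{thm:stable}, this set has volume at most $Cr^8\rho^{n-7}$ at the original scale.
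\end{proof}

\section{Oscillation of the Tangent Plane}\label{sec:osc}

We begin with the main new estimate, which needs no assumption on the index or the singular set. The angle between two tangent planes is measured by $|\nu(y)\wedge\nu(z)|^2=1-(\nu(y)\cdot\nu(z))^2$.

\begin{theorem}\label{thm:osc}
Let $n\geq2$ and let $V$ be a stationary integral $n$-varifold in $B_2\subset\R^{n+1}$ with $\|V\|(B_2)\leq\Lambda$. Then for all $r\in(0,1/24]$,
\begin{equation}\label{E:osc}
\int_{B_1}\int_{B_r(y)}|\nu(y)\wedge\nu(z)|^2\,d\|V\|(z)\,d\|V\|(y)\leq C(n)\Lambda^2r^{n+1}.
\end{equation}
\end{theorem}

\textbf{Note:} The upper bound in \eqref{E:mono} alone gives $C\Lambda^2r^n$. Two transverse hyperplanes with equal multiplicities show that \eqref{E:osc} is sharp in both $r$ and $\Lambda$.

\begin{proof}
In this proof $C$ depends only on $n$. Fix $\eta\in C_c^\infty(B_3)$ with $\eta\geq0$ and $\eta=1$ on $B_2$, and let $\eta_r:=r^{-n-1}\eta(\cdot/r)$. On $B_{7/4}$ define the smooth fields
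$$G:=\eta_r*(\nu\otimes\nu\,\|V\|),\qquad \mu:=\tr G,\qquad T:=\mu\,\mathrm{Id}-G.$$
Then $G\geq0$ and $|G|+|T|\leq C\mu$. Testing stationarity with the vector fields $\eta_r(x-\cdot)e_i$ gives $\dv T=0$. Furthermore,
\begin{equation}\label{E:sigma2}
(\mu^2-|G|^2)(x)=\iint\eta_r(x-y)\eta_r(x-z)|\nu(y)\wedge\nu(z)|^2\,d\|V\|(y)\,d\|V\|(z)\geq0.
\end{equation}
If $y\in B_1$ and $x,z\in B_r(y)$, then $x\in B_{5/4}$ and $\eta_r(x-y)=\eta_r(x-z)=r^{-n-1}$. Hence it suffices to prove
\begin{equation}\label{E:goal}
\int_{B_{5/4}}(\mu^2-|G|^2)\leq C\Lambda^2.
\end{equation}

Let $\Omega:=B_{3/2}$. From \eqref{E:mono}, treating $\rho\leq r$ and $\rho\geq r$ separately, we get
\begin{equation}\label{E:mu}
r\mu\leq C\Lambda\ \text{ on }\Omega,\qquad \int_{B_\rho(x)\cap\Omega}\mu\leq C\Lambda\rho^n\quad\text{for }x\in\Omega,\ \rho>0.
\end{equation}
Solve $\Delta w=\mu$ in $\Omega$ with $w=0$ on $\partial\Omega$. The Green function is bounded by $C|x-y|^{1-n}$, so summing \eqref{E:mu} over dyadic annuli gives $|w|\leq C\Lambda$. Therefore
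\begin{equation}\label{E:energy}
\int_\Omega|\nabla w|^2=-\int_\Omega w\mu\leq C\Lambda^2.
\end{equation}
Set $E:=\nabla^2w-G$. Expanding $|E|^2$ and using $\Delta w=\mu$, we obtain the pointwise identity
\begin{equation}\label{E:identity}
|E|^2+(\mu^2-|G|^2)=\big(|\nabla^2w|^2-(\Delta w)^2\big)+2\langle T,\nabla^2w\rangle.
\end{equation}
Fix $\phi\in C_c^\infty(\Omega;[0,1])$ with $\phi=1$ on $B_{5/4}$, and integrate \eqref{E:identity} against $\phi^2$. For the first term on the right, integration by parts and \eqref{E:energy} give
\begin{equation}\label{E:bochner}
\int\phi^2\big(|\nabla^2w|^2-(\Delta w)^2\big)=\int\Big(\Delta(\phi^2)|\nabla w|^2-\nabla^2(\phi^2)(\nabla w,\nabla w)\Big)\leq C\Lambda^2.
\end{equation}
For the second, since $\dv T=0$,
\begin{equation}\label{E:stress}
\int\phi^2\langle T,\nabla^2w\rangle=-2\int\phi\,T(\nabla\phi,\nabla w)\leq C\int\phi\,\mu|\nabla w|.
\end{equation}
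To estimate the last integral, consider the $C^1$ vector field $|\nabla w|\nabla w$. Where $\nabla w\neq0$, put $e:=\nabla w/|\nabla w|$. As $G\geq0$,
$$\dv(|\nabla w|\nabla w)=|\nabla w|\big(\mu+G(e,e)+E(e,e)\big)\geq|\nabla w|(\mu-|E|).$$
The two ends of this inequality vanish where $\nabla w=0$. Integrating it against $\phi$ and using \eqref{E:energy},
\begin{equation}\label{E:absorb}
\int\phi\,\mu|\nabla w|\leq\int|\nabla\phi||\nabla w|^2+\int\phi|E||\nabla w|\leq C\Lambda^2+C\Lambda\|\phi E\|_{L^2}.
\end{equation}
Combining \eqref{E:identity}--\eqref{E:absorb}, we arrive at
\begin{equation}\label{E:final}
\|\phi E\|_{L^2}^2+\int\phi^2(\mu^2-|G|^2)\leq C\Lambda^2+C\Lambda\|\phi E\|_{L^2}.
\end{equation}
Young's inequality absorbs the last term, and \eqref{E:goal} follows.
\end{proof}

Next we show that a stable ball centred at a singular point makes a definite contribution to \eqref{E:osc}.

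\begin{lemma}\label{lem:nonflat}
There is $\eps_0=\eps_0(n,\Lambda)>0$ such that if $V\in\sclass$, $\|V\|(B_2)\leq\Lambda$, $x\in\sing V\cap B_1$ and $0<\rho\leq\min\{s_V(x),1/4\}$, then
$$\int_{B_\rho(x)}\int_{B_\rho(x)}|\nu(y)\wedge\nu(z)|^2\,d\|V\|(y)\,d\|V\|(z)\geq\eps_0\rho^{2n}.$$
\end{lemma}

\begin{proof}
Otherwise, rescaling gives stable varifolds $V_j$ in $B_1$, with bounded mass and $0\in\sing V_j$, for which the double integral over $B_1\times B_1$ tends to zero. A subsequence converges to a stationary varifold $V'$ with $0\in\spt\|V'\|$. The double integral is lower semicontinuous, so almost every tangent plane of $V'$ equals one fixed hyperplane $H$.

By stationarity, $\|V'\|$ is locally invariant under translations parallel to $H$. Near the origin it is thus the product of Lebesgue measure on $H$ and a finite measure $\lambda$ on an interval. The lower bound in \eqref{E:mono} passes to the limit, and shows that each point of $\spt\lambda$ is an atom of mass bounded below. Hence $\spt\lambda$ is finite, and $\spt\|V'\|$ coincides with $H$ near the origin. By Theorem \ref{thm:compact}, $0\in\reg V_j$ for large $j$, a contradiction.
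\end{proof}

\begin{corollary}\label{cor:count}
Let $V\in\sclass$ satisfy $\|V\|(B_2)\leq\Lambda$, and let $0<\rho\leq1/48$. If $Y\subset\sing V\cap B_{3/4}$ is $\rho/8$-separated and $s_V\geq\rho$ on $Y$, then $|Y|\leq C(n,\Lambda)\rho^{1-n}$.
\end{corollary}

\begin{proof}
The sets $B_\rho(x)\times B_\rho(x)$, $x\in Y$, have overlap at most $C(n)$ and are contained in $\{(y,z):y\in B_1,\ |y-z|<2\rho\}$. Lemma \ref{lem:nonflat} and Theorem \ref{thm:osc} give $|Y|\eps_0\rho^{2n}\leq C\Lambda^2\rho^{n+1}$.
\end{proof}

\section{Singular Set Estimates}\label{sec:estimates}

We now prove Theorem \ref{thm:A}. The index enters only through the following count, a form of the covering arguments in \cite{Song,AMM}.

\begin{lemma}\label{lem:index}
Let $V\in\sclass$ and $0<t\leq1/48$. If $Y\subset B_{3/4}$ is $t$-separated and $s_V<32t$ on $Y$, then $|Y|\leq C(n)\folding(V)$.
\end{lemma}

\begin{proof}
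Let $Y'$ be a maximal $64t$-separated subset of $Y$. The balls $B_{32t}(y)$, $y\in Y'$, are disjoint and $V$ is unstable in each of them, so $|Y'|\leq\folding(V)$. The balls $B_{64t}(y)$, $y\in Y'$, cover $Y$, and each contains at most $C(n)$ points of $Y$.
\end{proof}

\begin{theorem}\label{thm:packing}
Let $n\geq8$, let $V\in\sclass$ satisfy $\|V\|(B_2)\leq\Lambda$, and let $r\in(0,1/2]$. Then every $r$-separated set $Z\subset\sing V\cap B_{3/4}$ satisfies
$$|Z|\leq C(n,\Lambda)\,\Psi_{\folding(V)}(r)\,r^{7-n}.$$
\end{theorem}

\begin{proof}
Put $J:=1+\folding(V)$ and $\rho_j:=2^{-j}/48$. We may assume $16r\leq\rho_0$, since otherwise $|Z|\leq C(n)$. Let $j_0$ be the largest integer with $\rho_{j_0}\geq16r$, and split $Z$ into
$$Z_0:=Z\cap\{s_V\geq\rho_0\},\qquad Z_j:=Z\cap\{\rho_j\leq s_V<2\rho_j\}\quad(1\leq j\leq j_0),$$
and a remainder $Z'$, on which $s_V<\rho_{j_0}<32r$.

By Lemma \ref{lem:index}, $|Z'|\leq C\folding(V)$. The lower bound in \eqref{E:mono}, applied to disjoint balls of radius $r/2$, gives $|Z'|\leq Cr^{-n}$. Thus
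$$|Z'|\leq C\min\{\folding(V)r^{n-7},r^{-7}\}\,r^{7-n}.$$

For $0\leq j\leq j_0$, let $Y_j$ be a maximal $\rho_j/8$-separated subset of $Z_j$. Then $|Y_j|\leq C\rho_j^{1-n}$ by Corollary \ref{cor:count}. Also $|Y_j|\leq CJ$; this is trivial for $j=0$ and follows from Lemma \ref{lem:index} for $j\geq1$. The balls $B_{\rho_j/8}(y)$, $y\in Y_j$, cover $Z_j$, so Corollary \ref{cor:stable} yields
$$|Z_j|\leq C\min\{J,\rho_j^{1-n}\}\,\rho_j^{n-7}r^{7-n}.$$
Split the sum over $j$ at $\rho_*:=J^{-1/(n-1)}$. Since $n\geq8$, both parts are geometric series, and
$$\sum_j\min\{J,\rho_j^{1-n}\}\rho_j^{n-7}\leq J\sum_{\rho_j\leq\rho_*}\rho_j^{n-7}+\sum_{\rho_j>\rho_*}\rho_j^{-6}\leq C\big(J\rho_*^{n-7}+\rho_*^{-6}\big)=2CJ^{\frac6{n-1}}.$$
Adding the bounds for $Z'$ and the $Z_j$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $Z$ maximal in Theorem \ref{thm:packing}, and recall that $\folding(V)\leq I$. The balls $B_{2r}(z)$, $z\in Z$, cover both $B_{r/8}(\sing V)\cap B_{1/2}$ and $B_r(\sing V\cap B_{1/2})$. Each has volume $Cr^{n+1}$ and mass at most $C\Lambda r^n$, which gives the first two estimates. The bounds on Hausdorff measure and Minkowski content follow from the same covers as $r\downarrow0$, because $\Psi_I(r)\to(1+I)^{6/(n-1)}$.
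\end{proof}

\section{Generalization to Riemannian Manifolds: Theorem \ref{thm:B}}\label{sec:riem}

Let $N$ and $V$ be as in Theorem \ref{thm:B}. We repeat Section \ref{sec:estimates} with geodesic balls, replacing the initial scale $\rho_0=1/48$ by a small constant depending on $n,\Lambda,K$. Only the number of disjoint unstable small geodesic balls is used. The index may therefore be understood in the usual sense or in that of \cite[Section 5]{AMM}.

By the comparison theorems, the bounds \eqref{E:mono} and the volume bounds for small balls hold with constants depending also on $K$. Hence so does Lemma \ref{lem:index}. Corollary \ref{cor:stable} follows as before from \cite[Theorem B]{AMM}, which contains Theorem \ref{thm:stable} for manifolds as in Theorem \ref{thm:B}, with a constant $C(n,\Lambda,K)$. We apply it to the metric $4\rho^{-2}g$, which obeys the same curvature and injectivity radius bounds as $g$. It remains to prove Corollary \ref{cor:count}.

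By \cite{JK}, about each point of $B_1^N(0)$ there are harmonic coordinates, on a ball whose radius depends only on $n$ and $K$, in which $\frac12\delta\leq g\leq2\delta$ and $|\partial g|\leq C(n,K)$. It is enough to count points in the central part of one such chart, since $C(n,K)$ of these parts cover $B^N_{3/4}(0)$. After a fixed rescaling, the next lemma replaces Theorem \ref{thm:osc}.

\begin{lemma}\label{lem:riem-osc}
Let $g$ be a smooth metric on $B_2\subset\R^{n+1}$ with $\frac12\delta\leq g\leq2\delta$ and $|\partial g|+|\textnormal{sec}|\leq L$. Let $V$ be a $g$-stationary integral $n$-varifold in $B_2$ with $\|V\|(B_\rho(x))\leq\Lambda\rho^n$ for all $x\in B_{7/4}$ and $\rho>0$. Then \eqref{E:osc} holds with a constant $C(n,L)$, where $\nu$ is the $g$-unit normal, viewed as a vector in $\R^{n+1}$.
\end{lemma}

\begin{proof}
Using convolution in the coordinates, define
$$G^{ij}:=\eta_r*(\nu^i\nu^j\|V\|),\qquad T^{ij}:=\eta_r*\big((g^{ij}-\nu^i\nu^j)\|V\|\big),\qquad\mu:=g_{ij}G^{ij}.$$
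Then $G\geq0$, and $\mu$ is comparable to $\eta_r*\|V\|$, so \eqref{E:mu} holds. Formula \eqref{E:sigma2} holds with all norms taken in $g(x)$. Thus it again suffices to prove \eqref{E:goal}.

Test stationarity with the vector field dual to $\eta_r(x-\cdot)\,dx^i$. As the Christoffel symbols are bounded, this gives $|\partial_jT^{ij}|\leq C\mu$, and hence $|\dv_gT|\leq C\mu$. As $g$ is Lipschitz, the tensor $R:=T-(\mu g^{-1}-G)$ satisfies $|R|\leq Cr\mu$. By \eqref{E:mu},
\begin{equation}\label{E:R}
\int_\Omega\big(|R|^2+|R|\mu\big)\leq Cr\int_\Omega\mu^2\leq C\Lambda^2.
\end{equation}

From now on all operators and integrals are those of $g$. Solve $\Delta w=\mu$ in $\Omega$ with zero boundary values. The Green function is still at most $C|x-y|^{1-n}$ by \cite{LSW}, so \eqref{E:energy} holds. Identity \eqref{E:identity} holds with $T-R$ in place of $T$, and \eqref{E:absorb} is unchanged. Three additional terms appear.

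First, Bochner's formula adds $-\int\phi^2\,\mathrm{Ric}(\nabla w,\nabla w)$ to \eqref{E:bochner}, which is at most $C\Lambda^2$. Second, \eqref{E:stress} acquires the term $-\int\phi^2\langle\dv T,\nabla w\rangle$, which is at most $C\int\phi\mu|\nabla w|$. Third, by \eqref{E:R},
$$\Big|\int\phi^2\langle R,\nabla^2w\rangle\Big|\leq\int\phi^2|R|(|E|+|G|)\leq C\Lambda\|\phi E\|_{L^2}+C\Lambda^2.$$
Hence \eqref{E:final} holds, and \eqref{E:goal} follows.
\end{proof}

To extend Lemma \ref{lem:nonflat} we use the Riemannian sheeting theorem (\cite[Theorem 18.2]{Wic}; see \cite[Section 5]{AMM} for the dependence of the constants). It provides $\eps_1=\eps_1(n,\Lambda,K)>0$ with the following property. Suppose that $x\in\spt\|V\|\cap B_1^N(0)$, that $\tau\leq\eps_1$, and that $V$ is stable in $B^N_{2\tau}(x)$. If $\exp_x^{-1}(\spt\|V\|\cap B^N_{2\tau}(x))$ is within Hausdorff distance $\eps_1\tau$ of $H\cap B_{2\tau}$ for some hyperplane $H\ni0$, then $x\in\reg V$.

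We claim that Lemma \ref{lem:nonflat} holds for geodesic balls in the charts above, provided $\rho$ is smaller than a constant depending on $n,\Lambda,K$. If not, there are counterexamples with radii tending to zero. Rescale each chart to unit size about the singular point $x_j$, and make a linear change of coordinates so that the metric is Euclidean at $x_j$. The metrics then converge to the Euclidean one in $C^1$, and so the maps $\exp_{x_j}$ converge locally uniformly to the identity. A subsequence of the varifolds converges to a Euclidean stationary varifold. The lower mass bounds persist, and the supports converge in Hausdorff distance. The proof of Lemma \ref{lem:nonflat}, which did not use integrality of the limit, shows that the limiting support is a hyperplane near the origin. The sheeting theorem now makes $x_j$ a regular point for large $j$, a contradiction.

Corollary \ref{cor:count} follows from this claim and Lemma \ref{lem:riem-osc}, exactly as before. This proves Theorem \ref{thm:B}, and with it Theorem \ref{thm:C}.

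\section{Optimality of the Exponent: Theorem \ref{thm:D}}\label{sec:examples}

We construct the examples for $n=7$ and then take products with flat tori. They are limits of Allen--Cahn solutions which are odd under the exchange of two copies of $\R^4$, as are the saddle solutions of Cabr\'e and Terra \cite{CT}. Our solutions are also monotone in each coordinate on a fundamental box. Monotonicity confines the singularities to the vertices of the box and identifies the tangent cones there.

\subsection{A class of monotone varifolds}

Write points of $\R^8$ as $z=(x,y)\in\R^4\times\R^4$, and let $\Pi:=\{x=y\}$. Put $\sigma_i:=1$ for $i\leq4$ and $\sigma_i:=-1$ for $i\geq5$. Given $\ell\in(0,\infty]^4$, set $\ell_{i+4}:=\ell_i$ and define the \emph{cell} and the \emph{slabs}
$$D_\ell:=\{z\in\R^8:0\leq z_i\leq\ell_i\text{ for all }i\},\qquad S_i:=\{z\in\R^8:0<z_i<\ell_i\}.$$
The \emph{walls} are the hyperplanes $\{z_i=m\ell_i\}$ with $m\in\Z$, where only $m=0$ is allowed if $\ell_i=\infty$. Let $\Gamma_\ell$ be the group generated by the reflections in the walls. Let $P_\ell$ be the set of \emph{vertices}, that is, of points lying on eight walls.

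\begin{definition}\label{def:class}
The class $\mclass_\ell$ consists of the pairs $(V,u)$, with $V$ a stationary integral $7$-varifold in $\R^8$ and $u\in BV_{\mathrm{loc}}(\R^8;\{\pm1\})$, such that:
\begin{enumerate}
\item[\textnormal{(1)}] $V$ and $u$ are $\Gamma_\ell$-invariant;
\item[\textnormal{(2)}] in each slab $S_i$, $V$ is stable and has discrete singular set;
\item[\textnormal{(3)}] in the interior of $D_\ell$ we have $\|V\|=\frac12|Du|$ and $\sigma_iD_iu\geq0$ for all $i$;
\item[\textnormal{(4)}] $\Pi\subset\spt\|V\|$.
\end{enumerate}
We write $\mclass_\infty$ when every $\ell_i$ is infinite.
\end{definition}

\textbf{Note:} If $i\leq4$ and $\ell_i<\infty$, the isometry $F_i$ which sends $(x_i,y_i)$ to $(\ell_i-y_i,\ell_i-x_i)$ and fixes the other coordinates maps $\mclass_\ell$ to itself. Composing such maps, we can move any vertex of $D_\ell$ lying on $\Pi$ to the origin.

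\begin{lemma}\label{lem:regular}
Let $(V,u)\in\mclass_\ell$.
\begin{enumerate}
\item[\textnormal{(a)}] $\|V\|=\frac12|Du|$ on all of $\R^8$. The unit normal $\nu$ of $\reg V$ pointing into $\{u=1\}$ satisfies $\sigma_i\nu_i\geq0$ in $S_i$.
\item[\textnormal{(b)}] $0\in\sing V\subset P_\ell$.
\item[\textnormal{(c)}] If $\|V\|(B_\rho(z))\leq\Lambda\rho^7$ for all $z$ and all $\rho\leq\rho_1$, then $|A|\leq C(\Lambda)/\min\{\rho_1,\dist(\cdot,P_\ell)\}$ on $\reg V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every point outside $P_\ell$ lies in a $\Gamma_\ell$-image of a slab, so $\sing V$ is countable. Suppose $\|V\|$ gives positive measure to a wall $H$. Since $\reg V$ is analytic and $H\setminus\sing V$ is connected, we get $H\subset\spt\|V\|$. The $3$-plane $H\cap\Pi$ contains a regular point, and near that point $\spt\|V\|$ coincides with $H$. This contradicts (4). The measure $|Du|$ also vanishes on the walls, because $u$ is even across them. Now (a) follows from (1) and (3), as reflections in the coordinates other than $z_i$ preserve $\nu_i$.

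The support of $V$ contains $\Pi$ and its reflection $\{x=-y\}$. These span $\R^8$, so $0\in\sing V$.

For the remaining claims, fix $i$. Let $\mathscr G$ be the family of stable stationary integral $7$-varifolds, in open subsets of $\R^8$, which have discrete singular set and for which $\nu_i$ locally does not change sign on the regular part. For these $|\nu_i|$ is a Jacobi field, so on each component of the regular part it is either positive or identically zero. By Theorem \ref{thm:compact}, $\mathscr G$ is closed under limits with bounded mass.

Consider a cone in $\mathscr G$. Its link $L\subset S^7$ is a closed embedded minimal hypersurface, and is connected by Frankel's theorem \cite{Frankel}. Integrating $\Delta_L|\nu_i|+|A|^2|\nu_i|=0$ over $L$ shows that $A\equiv0$ or $\nu_i\equiv0$. In the second case the cone is invariant under translation along $e_i$, and so is regular at the origin. In both cases it is a hyperplane. Applying this to tangent cones, we see from Theorem \ref{thm:compact} that members of $\mathscr G$ have no singular points. Convergence in $\mathscr G$ is therefore smooth everywhere. By compactness, a member of $\mathscr G$ in $B_1$ has $|A|(0)$ bounded in terms of its mass.

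If $d=\dist(z,P_\ell)>0$, then $B_{d/\sqrt8}(z)$ lies in an image of some slab $S_i$. In that ball $V$ belongs to $\mathscr G$, by (2) and (a). This proves (b) and, after rescaling, (c).
\end{proof}

For $f\in BV_{\mathrm{loc}}$, let $\mathbf v(f)$ denote the varifold with weight $|Df|$ whose planes are orthogonal to $Df/|Df|$. The next lemma shows that monotonicity prevents cancellation in the limit.

\begin{lemma}\label{lem:orient}
Let $U\subset\R^8$ be open and let $f_j\in BV_{\mathrm{loc}}(U)$ satisfy $\sigma_iD_if_j\geq0$ for all $i$. If $f_j\to f$ in $L^1_{\mathrm{loc}}(U)$ and $\mathbf v(f_j)$ converges to a rectifiable varifold $V$, then $\|V\|=|Df|$ in $U$.
\end{lemma}

\begin{proof}
The hyperplanes $H$ which have a unit normal $\nu(H)$ in the orthant $\{v:\sigma_iv_i\geq0\text{ for all }i\}$ form a closed set. On this set $\nu(H)$ is unique and depends continuously on $H$. For $\varphi\in C_c(U)$ we may thus pass to the limit in $\int\varphi\,dDf_j=\int\varphi\,\nu(H)\,d\mathbf v(f_j)$. We obtain $Df=\nu(T_zV)\|V\|$.
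\end{proof}

\begin{lemma}\label{lem:closed}
Let $(V_j,u_j)\in\mclass_{\ell^j}$ have locally uniformly bounded mass, and let $\ell^j\to\ell\in(0,\infty]^4$. Then there is $(V,u)\in\mclass_\ell$ such that, along a subsequence, $u_j\to u$ in $L^1_{\mathrm{loc}}$ and $V_j\to V$, smoothly away from $P_\ell$.
\end{lemma}

\begin{proof}
The limits exist by Allard's compactness theorem, Lemma \ref{lem:regular}(a) and $BV$ compactness. Condition (1) is clear, and (4) follows from the convergence of the supports. Theorem \ref{thm:compact} gives (2), and Lemma \ref{lem:orient} with $f_j=u_j/2$ gives (3). Smooth convergence follows from Theorem \ref{thm:compact} and Lemma \ref{lem:regular}(b).
\end{proof}

We now classify the cones in the class. The proof compares the coordinate functions of the position and of the normal, a device used by Perdomo \cite{Perdomo}; for first eigenvalue arguments based on reflections, see Choe--Soret \cite{CS}.

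\begin{lemma}\label{lem:cone}
If $(V,u)\in\mclass_\infty$ and $V$ is a cone, then $V$ is the Simons cone $\{|x|=|y|\}$ with multiplicity one, and $u=\operatorname{sign}(|x|-|y|)$.
\end{lemma}

\begin{proof}
The link $L$ is smooth by Lemma \ref{lem:regular}, and connected by Frankel's theorem. On $L$ we have
$$\Delta z_i+6z_i=0,\qquad\Delta\nu_i+|A|^2\nu_i=0.$$
Both $z_i$ and $\nu_i$ are odd under the $i$-th coordinate reflection. In particular $L$ meets $\{z_i=0\}$ orthogonally, so $L_i:=L\cap\{z_i>0\}$ has smooth boundary. Its closure is the image of $L$ under $z_i\mapsto|z_i|$, so $L_i$ is connected. The function $\nu_i$ is not identically zero, since otherwise $V$ would be translation invariant and hence regular at $0$. Thus $z_i$ and $\sigma_i\nu_i$ are positive on $L_i$ and vanish on its boundary. They are therefore the first Dirichlet eigenfunctions on $L_i$ of $-\Delta$ and $-\Delta-|A|^2$, with eigenvalues $6$ and $0$ respectively. Using each as a test function for the other operator, we find
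$$\int_L(|A|^2-6)\,\nu_i^2\geq0,\qquad\int_L(6-|A|^2)\,z_i^2\geq0.$$
As $|\nu|=|z|=1$ on $L$, the sum of these sixteen integrals is zero, so each of them vanishes. The first eigenvalue is simple, and hence $\nu_i=c_iz_i$ on $L$ for constants $c_i$ with $\sigma_ic_i>0$.

By (4), $L$ contains every point $(x,x)$ with $|x|^2=\frac12$. At these points $\nu\cdot z=0$ gives $c_{i+4}=-c_i$, and then $|\nu|=1$ gives $c_i^2=1$. So $\nu=(x,-y)$ on $L$, and $\nu\cdot z=0$ shows that $L\subset\{|x|=|y|\}\cap S^7$. Both are closed connected $6$-manifolds, so they coincide. The claims on the multiplicity and on $u$ follow from Lemma \ref{lem:regular}(a).
\end{proof}

By Lemmas \ref{lem:closed} and \ref{lem:cone}, the blow-ups at the origin of any $(V,u)\in\mclass_\ell$ converge to this Simons pair.

\subsection{Existence}

Let $W(t):=\frac14(1-t^2)^2$ and $h:=2\sqrt2/3$, and consider the energy
$$\mathcal E_\eps(v):=\frac1h\int\Big(\frac\eps2|\nabla v|^2+\frac{W(v)}\eps\Big).$$
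The normalisation gives the one-dimensional profile $\tanh(s/(\sqrt2\eps))$ unit energy. The function $f:=\frac14(3v-v^3)$ satisfies $\int|\nabla f|\leq\mathcal E_\eps(v)$.

\begin{theorem}[{\cite[Theorem 1]{HT}, \cite[Theorem 2.1]{TW}}]\label{thm:AC}
Let $\eps_j\to0$, and let $v_j:\R^8\to[-1,1]$ solve $\eps_j^2\Delta v_j=W'(v_j)$ with locally uniformly bounded energy. Put $f_j:=\frac14(3v_j-v_j^3)$. Along a subsequence, $v_j$ converges in $L^1_{\mathrm{loc}}$ to some $u\in BV_{\mathrm{loc}}(\R^8;\{\pm1\})$, $\mathbf v(f_j)$ converges to a stationary integral varifold $V$, and $|v_j|\to1$ locally uniformly outside $\spt\|V\|$. If the $v_j$ are stable critical points in an open set $U$, then $V$ is stable in $U$ and has discrete singular set there.
\end{theorem}

\begin{lemma}\label{lem:exist}
For every sufficiently large integer $k$ and $\ell=(1,1,1,k)$, there is $(V_k,u_k)\in\mclass_\ell$ with $\|V_k\|(D_\ell)\leq\sqrt2\,k$. The varifold $V_k$ is invariant under $(x,y)\mapsto(y,x)$ and under permutations of $x_1,x_2,x_3$.
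\end{lemma}

\begin{proof}
We work on the torus $\T:=\R^8/\prod_i2\ell_i\Z$, which consists of $2^8$ cells. Let $\mathcal K$ be the set of $\Gamma_\ell$-invariant functions $v\in H^1(\T)$ which are invariant under permutations of $x_1,x_2,x_3$ and satisfy
$$|v|\leq1,\qquad v(y,x)=-v(x,y),\qquad\sigma_i\partial_iv\geq0\ \text{ in }D_\ell\text{ for all }i.$$
This set is non-empty and weakly closed, so $\mathcal E_\eps$ has a minimiser $v=v_\eps$ in $\mathcal K$.

\emph{Step 1: $v$ solves the equation.} Let $\tilde v$ be the solution of $-\eps^2\Delta\tilde v+2\tilde v=3v-v^3$ on $\T$. The function $3t-t^3$ is odd and increases from $-2$ to $2$ on $[-1,1]$. Hence $\tilde v$ has the symmetries of $v$, and $|\tilde v|\leq1$. The function $\sigma_i\partial_i\tilde v$ vanishes on $\partial S_i$ and satisfies
$$(-\eps^2\Delta+2)(\sigma_i\partial_i\tilde v)=3(1-v^2)\sigma_i\partial_iv\geq0\quad\text{in }S_i,$$
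so it is non-negative in $S_i$. Thus $\tilde v\in\mathcal K$. Now $\tilde v$ is the unique minimiser on $H^1(\T)$ of
$$\mathcal F(\xi):=\frac1{h\eps}\int_\T\Big(\frac{\eps^2}2|\nabla\xi|^2+W(v)+W'(v)(\xi-v)+(\xi-v)^2\Big).$$
Since $W''\leq2$ on $[-1,1]$, we have
$$\mathcal E_\eps(\tilde v)\leq\mathcal F(\tilde v)\leq\mathcal F(v)=\mathcal E_\eps(v)\leq\mathcal E_\eps(\tilde v).$$
Therefore $\tilde v=v$, which says that $\eps^2\Delta v=W'(v)$.

\emph{Step 2: an energy bound.} Let $b(z):=\sum_{i\leq3}(x_i-y_i)$. For small $t>0$, the hyperplane $\{x_4-y_4+tb=0\}$ meets $D_\ell$ in a set of area
$$a_t=\sqrt{2+6t^2}\int_{[0,1]^6}(k-t|b|).$$
Fix $t$ so small that $a_t<\sqrt2\,k$. Let $d$ be the signed distance to this hyperplane, positive where $x_4-y_4+tb>0$. The function $\tanh(d/(\sqrt2\eps))$ on $D_\ell$, extended by reflection, lies in $\mathcal K$. By the coarea formula its energy tends to $2^8a_t$ as $\eps\to0$. Theorem \ref{thm:AC} now gives a limit $(V,u)$ of the $v_\eps$ along a sequence $\eps\to0$, with
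\begin{equation}\label{E:strict}
\|V\|(\T)<2^8\sqrt2\,k.
\end{equation}
The varifold $V$ has the required symmetries, and condition (1) of Definition \ref{def:class} holds. Condition (3) follows from Lemma \ref{lem:orient}. Condition (4) holds because $v_\eps=0$ on $\Pi$.

\emph{Step 3: stability in the slabs.} Suppose that for some $i$ we have $\partial_iv_\eps\equiv0$ along a subsequence. If $i\notin\{4,8\}$, the symmetries imply that $v_\eps$ depends only on $x_4$ and $y_4$. It then vanishes on $\{x_4=y_4\}$ and on the reflections of this hyperplane. Their union lies in $\spt\|V\|$ and has area $2^8\sqrt2\,k$ in $\T$, contradicting \eqref{E:strict}.

If $i\in\{4,8\}$, then $v_\eps$ is independent of $x_4$ and $y_4$. Hence $\spt\|V\|$ contains the $2$-torus on which the other six coordinates vanish. There are $4k^2$ disjoint balls of radius $\frac12$ centred on this torus, so $\|V\|(\T)\geq4k^2\omega_72^{-7}$. This contradicts \eqref{E:strict} when $k$ is large.

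For small $\eps$, therefore, $\sigma_i\partial_iv_\eps$ is a non-negative and non-trivial solution of the linearised equation in $S_i$. It is positive by the strong maximum principle, and so $v_\eps$ is stable in $S_i$. Condition (2) follows from Theorem \ref{thm:AC}. Finally, \eqref{E:strict} and Lemma \ref{lem:regular}(a) give the mass bound.
\end{proof}

A ball of radius $k$ meets at most $Ck^6$ cells. By the monotonicity formula, there is thus an absolute constant $C$ with
\begin{equation}\label{E:ratio}
\|V_k\|(B_\rho(z))\leq C\rho^7\qquad\text{for all }z\in\R^8\text{ and }\rho\leq k.
\end{equation}

\subsection{The index of the examples}

Near the vertices we need a curvature bound which is uniform in $k$ and lies below the Hardy constant $25/4$.

\begin{lemma}\label{lem:vertex}
There is $\delta\in(0,1/4)$ such that, for all large $k$ and every vertex $p$,
$$|A|^2(z)\,|z-p|^2\leq\tfrac{49}8\qquad\text{for all }z\in\reg V_k\cap B_\delta(p).$$
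\end{lemma}

\begin{proof}
Suppose not. Then along a sequence $k\to\infty$ the inequality fails at points $z^k\in\reg V_k$ with $|z^k-p^k|\to0$. By reflection we may take $p^k$ to be a vertex of the cell. After passing to a subsequence, we can write $p^k=(a,s_k;b,t_k)$ with fixed $a,b\in\{0,1\}^3$ and with $s_k,t_k\in\{0,k\}$.

We first show that $s_k=t_k$ for large $k$. The rescaled varifolds $k^{-1}V_k$ descend to $\T^8=\R^8/(2\Z)^8$, where they have mass at most $2^8\sqrt2$. Their supports contain the translates of $\Pi$ by $\frac2k\Z^3\times\{0\}$. Hence the support of any limit contains the set $\{x_4=\pm y_4\}\subset\T^8$. This set already has area $2^8\sqrt2$, so it is the whole support. As the supports converge, vertices with $s_k\neq t_k$ are at distance at least $k/2$ from $\spt\|V_k\|$ for large $k$.

Using the symmetries in Lemma \ref{lem:exist}, we may assume that $a\geq b$ in each component. Apply the maps $F_i$ which move $(b,t_k;b,t_k)$ to the origin, keeping the same notation. Then $p^k$ becomes the fixed point $p=(a-b,0;0,0)$. By \eqref{E:ratio} and Lemma \ref{lem:closed}, a subsequence of $(V_k,u_k)$ converges to some $(V,u)\in\mclass_{(1,1,1,\infty)}$, and $p\in\spt\|V\|$.

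Suppose $p\neq0$. The blow-up of $(V,u)$ at the origin is the Simons pair, and $p$ lies in $\{|x|>|y|\}$. So for some $\tau\in(0,1)$ we have $u=1$ near $\tau p$. The monotonicity in condition (3), applied to translation by $(1-\tau)p$, gives $u=1$ near $p$ within the cell. By reflection, $u=1$ in a full neighbourhood of $p$. This contradicts $p\in\spt\|V\|$ and Lemma \ref{lem:regular}(a). Hence $p=0$.

Write $\Theta(V,\rho):=\|V\|(B_\rho)/(\omega_7\rho^7)$, and let $\theta$ be the density of the Simons cone. Both $V$ and $V_k$ have density $\theta$ at the origin. For fixed $\tau,\rho>0$ and large $k$, the monotonicity formula gives
$$\theta\leq\Theta(V_k,\tau|z^k|)\leq\Theta(V_k,\rho).$$
The right side tends to $\Theta(V,\rho)$ as $k\to\infty$, and this tends to $\theta$ as $\rho\to0$. By Lemma \ref{lem:closed}, a subsequence of $|z^k|^{-1}V_k$ therefore converges, smoothly away from the origin, to a member of $\mclass_\infty$ with constant density ratio. This limit is a cone, so it is the Simons cone by Lemma \ref{lem:cone}. Thus $|A|^2(z^k)|z^k|^2\to6<\frac{49}8$, a contradiction.
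\end{proof}

We count negative directions with the Cwikel--Lieb--Rozenblum inequality, in the form due to Li--Yau and Levin--Solomyak.

\begin{theorem}[\cite{LY,LS}]\label{thm:CLR}
Let $M^n$, $n\geq3$, be a Riemannian manifold, not necessarily complete, such that $\|f\|^2_{L^{2n/(n-2)}}\leq C_S\int_M(|\nabla f|^2+f^2)$ for all $f\in C_c^1(M)$. Then for bounded $q\geq0$, the form $\int_M(|\nabla f|^2+f^2-qf^2)$ on $C_c^1(M)$ has index at most $C(n,C_S)\int_Mq^{n/2}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $\Sigma_k$ be the quotient of $k^{-1}V_k\times\R^{n-7}$ in $\T^{n+1}$. It has multiplicity one and mass at most $2^{n+1}\sqrt2$, and its regular part $M$ is two-sided. By Lemma \ref{lem:regular}(b) and periodicity, its singular set is a finite union of parallel $(n-7)$-tori which contains the quotient of
$$\big(\tfrac2k\Z^3\times\{0\}\big)\times\big(\tfrac2k\Z^3\times\{0\}\big)\times\R^{n-7}.$$
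This quotient consists of $k^6$ tori at mutual distance at least $2/k$, which gives both lower bounds in the theorem.

To bound the index we use Hardy's inequality on minimal submanifolds \cite{Carron}. On $\reg V_k$ the vector field $(z-p)/|z-p|^2$ has tangential divergence at least $5|z-p|^{-2}$. Integration by parts and the Cauchy--Schwarz inequality give
$$\int\frac{f^2}{|z-p|^2}\leq\frac4{25}\int|\nabla f|^2\qquad\text{for }f\in C_c^1(\reg V_k).$$
Apply this to $\chi f$, where $\chi$ is a cut-off function equal to $1$ on $B_\delta(p)$ and supported in $B_{1/2}(p)$. Since $\frac{49}8\cdot\frac4{25}<\frac{99}{100}$, Lemma \ref{lem:vertex} yields
$$\int_{B_\delta(p)}|A|^2f^2\leq\frac{99}{100}\int_{B_{1/2}(p)}|\nabla f|^2+C\int_{B_{1/2}(p)}f^2.$$
The balls $B_{1/2}(p)$, $p\in P_\ell$, are disjoint. Outside the balls $B_\delta(p)$ we use the bound $|A|\leq C/\dist(\cdot,P_\ell)$, which follows from Lemma \ref{lem:regular}(c) and \eqref{E:ratio}. Now rescale by $k^{-1}$ and integrate over the factor $\T^{n-7}$. With $d:=\dist((x_4,y_4),\Z^2)\leq1$, we obtain for all $f\in C_c^1(M)$
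$$\int_M\big(|\nabla f|^2-|A|^2f^2\big)\geq\frac1{100}\int_M\big(|\nabla f|^2+f^2-qf^2\big),\qquad q:=\frac{C}{(k^{-1}+d)^2},$$
where $C$ is independent of $k$.

Embed $\T^{n+1}$ isometrically in $\R^{2n+2}$ as a product of circles. Then $M$ has mean curvature at most $C(n)$, so the Michael--Simon inequality \cite{MS} gives the hypothesis of Theorem \ref{thm:CLR} with $C_S=C_S(n)$. For $\rho\leq1$, the set $\{d\leq\rho\}$ is covered by $C\rho^{1-n}$ balls of radius $\rho$. Hence $\haus^n(M\cap\{d\leq\rho\})\leq C\rho$ by \eqref{E:ratio}. Summing over dyadic values of $\rho$ between $k^{-1}$ and $1$, we conclude that
$$\ind(\reg\Sigma_k)\leq C\int_M(k^{-1}+d)^{-n}\leq Ck^{n-1}.$$

An estimate with exponent $\alpha\geq0$ in place of $6/(n-1)$ in Theorem \ref{thm:C} would now give $k^6\leq Ck^{\alpha(n-1)}$ for all large $k$. This forces $\alpha\geq6/(n-1)$. For Theorems \ref{thm:A} and \ref{thm:B}, lift $\Sigma_k$ to $\R^{n+1}$, restrict it to $B_1$, and dilate by $2$. The index does not increase, because $B_1$ embeds in $\T^{n+1}$. The singular set in $B_{1/2}$ still has measure and Minkowski content at least $C^{-1}k^6$, so the same conclusion holds.
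\end{proof}

\end{document}
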